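\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{subsection}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\bA}{\mathbb{A}}\newcommand{\bC}{\mathbb{C}}\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}\newcommand{\bT}{\mathbb{T}}\newcommand{\bU}{\mathbb{U}}
\newcommand{\bZ}{\mathbb{Z}}\newcommand{\bH}{\mathbb{H}}
\newcommand{\cE}{\mathcal{E}}\newcommand{\cF}{\mathcal{F}}\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}\newcommand{\cN}{\mathcal{N}}\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}\newcommand{\cV}{\mathcal{V}}\newcommand{\sL}{\mathscr{L}}
\newcommand{\fp}{\mathfrak{p}}\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ee}{\mathbf{e}}\newcommand{\mm}{\mathbf{m}}\newcommand{\nn}{\mathbf{n}}
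\newcommand{\tp}{{}^t\!}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Sp}{Sp}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\Eis}{Eis}\DeclareMathOperator{\Gal}{Gal}
\newcommand{\sph}{\mathrm{sph}}

\title[Trivial zeros and non-quadratic twists]{Trivial zeros of standard $p$-adic $L$-functions twisted by non-quadratic characters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Greenberg's leading term formula at crystalline trivial zeros for non-self-dual twists of even symmetric powers of non-CM Hilbert modular forms. The same holds for standard $L$-functions on $\Sp_{2n}$ if the Galois representation is irreducible and the relevant Selmer group vanishes. The proof uses two families of Klingen Eisenstein series on $\Sp_{2n+2}$, built from sections at $p$ which intertwine $\bU_p$-operators.
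\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A $p$-adic $L$-function has a trivial zero when the factor at $p$ in its interpolation formula vanishes. Extending conjectures of Gross \cite{Gro} and Mazur--Tate--Teitelbaum \cite{MTT}, Greenberg \cite{Gre} predicted that the complex $L$-value then reappears in a derivative, multiplied by an $\sL$-invariant. For representations of Steinberg type at $p$, this has been proved in many cases, for example in \cite{GS,Ros,LR,BGW}. For representations unramified at $p$, the $\sL$-invariant is a global quantity and less is known. The formula holds for Hecke characters of totally real fields, where it is the Gross--Stark conjecture \cite{DDP,Ven,DKV}, for modular forms of odd weight \cite{Ben}, for symmetric powers of CM forms \cite{Har}, and for the untwisted adjoint of a modular form \cite{Das}. In this paper we treat standard $L$-functions of symplectic groups of any rank, twisted by characters $\psi$ with $\psi^2\neq 1$. Over $\bQ$ these are the $p$-adic $L$-functions of Liu--Rosso \cite{LR}, who proved the formula at their semistable trivial zeros.

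Let $F$ be a totally real field, $p$ an odd prime unramified in $F$, and $\fp_1,\dots,\fp_r$ the primes above $p$. Fix an isomorphism $\bC\cong\overline{\bQ}_p$. We normalize class field theory so that uniformizers correspond to geometric Frobenius elements.

Let $n\geq 1$ and let $\Pi$ be a self-dual regular algebraic cuspidal representation of $\GL_{2n+1}(\bA_F)$ with trivial central character. Write its infinitesimal character at $\sigma:F\to\bR$ as $\{0,\pm m_{\sigma,j}\}$ with $m_{\sigma,1}>\dots>m_{\sigma,n}>0$. We assume that $\Pi$ is unramified and ordinary at each $\fp\mid p$. This means that $\Pi_\fp$ is induced from unramified characters $1,\alpha_{\fp,1}^{\pm1},\dots,\alpha_{\fp,n}^{\pm1}$ such that the characters
\[
 \eta_{\fp,j}(y)=\alpha_{\fp,j}(y)\prod_{\sigma\mid\fp}\sigma(y)^{m_{\sigma,j}},\qquad y\in F_\fp^\times,
\]
take values in $p$-adic units. Let $\rho$ be the Galois representation of $\Pi$, over a large finite extension $E$ of $\bQ_p$. Its restriction to $\Gal_{F_\fp}$ has a stable flag with successive characters $\eta_{\fp,1},\dots,\eta_{\fp,n},1,\eta_{\fp,n}^{-1},\dots,\eta_{\fp,1}^{-1}$. Denote by $\Fil^+_\fp\subset\Fil^0_\fp$ the steps of dimension $n$ and $n+1$.

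Let $\psi$ be a finite order Hecke character of $F$ with
\begin{equation}\label{eq:psi}
 \psi^2\neq1,\qquad \psi_\sigma(-1)=(-1)^{n+1}\ \text{ for all }\sigma,\qquad \psi_\fp=1\ \text{ for all }\fp\mid p.
\end{equation}
The second condition says that $s=1$ is critical for $\Pi\otimes\psi$, and the third produces the trivial zero. Let $S$ be a finite set of places containing those above $2p\infty$ and those where $F$, $\Pi$ or $\psi$ ramifies. Let $\Gamma$ be the Galois group of the cyclotomic $\bZ_p$-extension of $F$, with cyclotomic character $\kappa:\Gamma\to1+p\bZ_p$. There is a bounded measure $\mu$ on $\Gamma$ such that, for every finite order character $\chi$,
\begin{equation}\label{eq:interp}
 \int\chi\,d\mu=\prod_{\fp\mid p}\Big(\gamma(1,\chi_\fp)\prod_{j=1}^n\gamma(1,\alpha_{\fp,j}\chi_\fp)\Big)^{-1}\cdot L^S(1,\Pi\otimes\psi\chi),
\end{equation}
where $\gamma$ is Tate's local factor. See \cite{BS,Liu20,LR} for $F=\bQ$, and Proposition~\ref{prop:const} in general. We omit the period, which would rescale both sides of our formula by the same constant. Put $L_p(s)=\int\kappa^{s-1}d\mu$.

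For unramified $\chi_\fp$ one has $\gamma(1,\chi_\fp)^{-1}=(1-\chi_\fp(p)^{-1})/(1-\chi_\fp(p)q_\fp^{-1})$, where $q_\fp$ is the norm of $\fp$. So $r$ factors in \eqref{eq:interp} vanish at $\chi=1$. Removing them leaves
\[
 L^*=\prod_{\fp\mid p}\Big(\frac{1}{1-q_\fp^{-1}}\prod_{j=1}^n\frac{1-\alpha_{\fp,j}(p)^{-1}}{1-\alpha_{\fp,j}(p)q_\fp^{-1}}\Big)\cdot L^S(1,\Pi\otimes\psi).
\]
By \cite{JS}, both $L^*$ and $\mu$ are non-zero.

We recall the $\sL$-invariant. Put $V=\rho\otimes\psi^{-1}$. Let $\cH\subset H^1(\Gal_{F,S},V)$ consist of the classes whose restriction at every $\fp\mid p$ lies in $H^1(F_\fp,\Fil^0_\fp)$. After choosing bases of the lines $\Fil^0_{\fp_i}/\Fil^+_{\fp_i}$, a class $c\in\cH$ has components $c_i\in\Hom_{\rm cont}(F_{\fp_i}^\times,E)$. Greenberg's Selmer group $\Sel(V)$ is the kernel of
\begin{equation}\label{eq:res}
 \cH\longrightarrow\bigoplus_{i=1}^r\Hom_{\rm cont}(\cO_{\fp_i}^\times,E).
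\end{equation}
Suppose that $\rho$ is absolutely irreducible and $\Sel(V)=0$. Complex conjugations have trace $-1$ on $V$ by \cite{Tay}, so the Greenberg--Wiles formula gives $\dim\cH\geq[F:\bQ]$, and \eqref{eq:res} is an isomorphism. With $\log_i=\log_p\circ N_{F_{\fp_i}/\bQ_p}$ and $\ord_i=\ord_{\fp_i}$, there are then unique $c^{(j)}\in\cH$ and $\sL_{ij}\in E$ such that
\[
 c^{(j)}_i=\delta_{ij}\log_i-\sL_{ij}\ord_i .
\]
Greenberg's $\sL$-invariant is $\sL=\det(\sL_{ij})$. It does not depend on the chosen bases.

\begin{thm}\label{thm:A}
Let $\Pi$ and $\psi$ be as above. Assume that $\rho$ is absolutely irreducible and that $\Sel(V)=0$. Then $L_p(s)$ vanishes to order at least $r$ at $s=1$, and
\[
 \frac{L_p^{(r)}(1)}{r!}=\sL\cdot L^*.
\]
\end{thm}

For $n=0$, this formula is the theorem of \cite{DKV}, moved from $s=0$ to $s=1$ by the functional equation. The two hypotheses are expected always to hold, and they can be verified for symmetric powers.

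\begin{thm}\label{thm:B}
Let $\pi_0$ be a non-CM regular algebraic cuspidal representation of $\GL_2(\bA_F)$, unramified and ordinary above $p$, with central character $\omega_0$. For every $n\geq1$ and every $\psi$ satisfying \eqref{eq:psi}, the conclusion of Theorem~\ref{thm:A} holds for $\Pi=\Sym^{2n}\pi_0\otimes\omega_0^{-n}$.
\end{thm}

In particular this covers all even symmetric powers of a non-CM elliptic curve over $\bQ$ at an odd prime of good ordinary reduction. To our knowledge the result is new even for $n=1$ and $F=\bQ$. The proof in \cite{Das} relies on a pole of the Rankin--Selberg $L$-function, which disappears after twisting. Moreover, $V$ is not self-dual, so it is not a constituent of the adjoint representation of $\rho$, and its cohomology is not seen by Hida families through $\Pi$.

We obtain the classes in $\cH$ from Eisenstein congruences on $\Sp_{2n+2}$. Two families $\cE,\cE'$ of Klingen Eisenstein series, attached to $\psi$ and $\psi^{-1}$, pass through the parameter $\Pi\boxplus\psi\boxplus\psi^{-1}$. There is also a classical Eisenstein series $\cG$ with this parameter on which the $\bU_p$-operators do not act semisimply. We construct all three by pullback, in the manner of \cite{SU}, from the sections of \S\ref{sec:local}. A combination of them, modeled on \cite{DDP,Ven}, is cuspidal to a high order. We then build a Hecke operator which kills the cusp forms and $\cE'$, as an $r\times r$ determinant. This step adapts the determinant argument of \cite{DKV} to orthogonal pseudo-characters. Comparing its effect on $\cE$ and on $\cG$ gives the formula.

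We use Arthur's classification for symplectic groups \cite{Art}. The results on which it was conditional are supplied by \cite{AGIKMS,HD}.

\section{$\bU_\fp$-equivariant Siegel sections at $\fp$}\label{sec:local}

\subsection{Setting and notation}
Put $G_m=\Sp_{2m}$, and
\[
 \mm(a)=\begin{bmatrix}a&0\\0&\tp a^{-1}\end{bmatrix},\qquad
 \nn(y)=\begin{bmatrix}1&y\\0&1\end{bmatrix},\qquad
 w_m=\begin{bmatrix}0&-1\\1&0\end{bmatrix}.
\]
Let $P_m$ be the Siegel parabolic. Let $I_m(s,\xi)$ be the space of smooth functions on $G_m$ with $f(\mm(a)\nn(y)g)=\xi(\det a)|\det a|^{s+(m+1)/2}f(g)$. Denote by $D_m,N_m\subset\GL_m$ the diagonal and upper unipotent subgroups, by $B_m\subset P_m$ the corresponding Borel subgroup, and by $B_m^u$ its unipotent radical. We write $T[a]=\tp aTa$.

We use two subgroups of $G_{2n+1}$. In $G_{n+1}\times G_n$, the factors act on the first $n+1$ and the last $n$ coordinates. In $G_{2n}\times G_1$, the factor $G_1$ acts on the $(n+1)$-th coordinate, which we call the middle one. For $T\in\Sym_{2n+1}$, write
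\[
 T=\begin{bmatrix}\beta&x\\ \tp x&\beta'\end{bmatrix},\qquad \beta\in\Sym_{n+1},\quad\beta'\in\Sym_n .
\]
Let $T_0\in\Sym_{2n}$ be obtained by deleting the middle row and column. Let $x_0$ consist of the first $n$ rows of $x$, and put $t(T)=\det T/\det T_0$.

In the rest of this section we work over $F_\fp$, with valuation ring $\cO$ and residue field of order $q$. The additive character $\ee$ has conductor $\cO$, and lattices of integral matrices have volume $1$. We let $\chi$ be a finite order character of $F_\fp^\times$ with $\chi(-1)=1$.

\subsection{The operators at $\fp$}
Let $D_m^+$ consist of the $a=\diag(a_1,\dots,a_m)$ with $a_j/a_{j+1}\in\cO$ and $a_m\in\cO$. Put $\delta_m^{1/2}(a)=\prod_j|a_j|^{m+1-j}$. On vectors fixed by $B_m^u(\cO)$, define
\[
 U_a=\delta_m^{1/2}(a)\sum_{u\in B^u_m(\cO)/\mm(a)B_m^u(\cO)\mm(a)^{-1}}u\,\mm(a).
\]
It induces the action of $a$ on the normalized Jacquet module. For $G_{n+1}\times G_n$ we write $U_a$ for the operators of the first factor and $U'_b$ for those of the second.

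\subsection{Two test sections}
Let $\Omega\subset\GL_n(\cO)$ consist of the matrices whose leading principal minors are units. Define
\[
 \phi_\chi(T_0)=\begin{cases}\chi(\det 2x_0),& T_0\text{ is integral},\ \beta'\equiv0\bmod\fp,\ x_0\in\Omega,\\0,&\text{otherwise},\end{cases}
\]
and $\hat\phi_\chi(y)=\int\phi_\chi(T_0)\ee(\tr T_0y)\,dT_0$. Every $T_0$ in the support of $\phi_\chi$ is unimodular and hyperbolic.

Let $N'$ be the unipotent radical of the parabolic subgroup of $G_{2n+1}$ which has Levi factor $\GL_{2n}\times G_1$ and contains $\nn(\Sym_{2n})$. For $h\in I_1(s,\chi)$, let $f^0_h\in I_{2n+1}(s,\chi)$ be supported on the open and closed set $P_{2n+1}w_{2n}N'(\cO)G_1(\cO)$, with $f^0_h(w_{2n}uk)=h(k)$ for $u\in N'(\cO)$ and $k\in G_1(\cO)$. Put
\begin{equation}\label{eq:twist}
 f_h(g)=\int_{\Sym_{2n}}\hat\phi_\chi(-y)f_h^0(g\nn(y))\,dy .
\end{equation}
This is a twisting operator as in \cite{BS}: it multiplies the $T$-th Fourier coefficient of an automorphic form by $\phi_\chi(T_0)$. Let $f^\flat_\chi\in I_{2n}(s+\frac12,\chi)$ be supported on the big cell, with $f^\flat_\chi(w_{2n}\nn(y))=\hat\phi_\chi(y)$.

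\begin{lem}\label{lem:section}
\textup{(1)} For $g\in G_{2n}$ and $k\in G_1(\cO)$, we have $f_h(gk)=h(k)f^\flat_\chi(g)$.

\textup{(2)} If $h(w_1\nn(y))=\int_\cO\omega(t)\ee(ty)\,dt$ with $\omega$ integrable, then
\[
 f_h(w_{2n+1}\nn(Y))=\int W(T)\ee(\tr TY)\,dT,\qquad W(T)=\mathbf 1_{\Sym_{2n+1}(\cO)}(T)\,\phi_\chi(T_0)\,\omega(t(T)).
\]
\end{lem}

\begin{proof}
The function $g\mapsto f_h^0(gk)$ is supported on $P_{2n}w_{2n}\nn(\Sym_{2n}(\cO))$ and equals $h(k)$ on $w_{2n}\nn(\Sym_{2n}(\cO))$. Since $\hat\phi_\chi$ is invariant under $\Sym_{2n}(\cO)$, (1) follows.

For (2), let $y_1$ be the middle entry of $Y$, and $y\in F_\fp^{2n}$ the rest of the middle column. Row reduction of $(1\ \,Y)$ gives
\[
 f_h(w_{2n+1}\nn(Y))=h(w_1\nn(y_1))\cdot\begin{cases}\mathbf 1_{\cO^{2n}}(y)\,\hat\phi_\chi(Y_0),&y_1\in\cO,\\
 |y_1|^{-n}\,\mathbf 1_{\cO^{2n}}(y/y_1)\,\hat\phi_\chi(Y_0-y\,\tp y/y_1),&y_1\notin\cO.\end{cases}
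\]
On the support of $W$, the middle column of $T$ consists of $T_0z$ and $t+T_0[z]$, with $z\in\cO^{2n}$ and $t\in\cO$. So the integral in (2) equals
\[
 h(w_1\nn(y_1))\int\phi_\chi(T_0)\ee(\tr T_0Y_0)\int_{\cO^{2n}}\ee(y_1T_0[z]+2\,\tp zT_0y)\,dz\,dT_0 .
\]
As $T_0$ is unimodular and hyperbolic, the inner integral is $\mathbf 1_{\cO^{2n}}(y)$ if $y_1\in\cO$, and is $|y_1|^{-n}\mathbf 1_{\cO^{2n}}(y/y_1)\ee(-T_0[y]/y_1)$ otherwise.
\end{proof}

For $\mathrm{Re}(s)>-1$ we make two choices of $h$:
\begin{equation}\label{eq:h}
\begin{aligned}
 h_\chi&:& \omega(t)&=\chi(t)|t|^s,& h_\chi(1)&=\gamma(1+s,\chi)^{-1},\\
 h_\sph&:& \omega(t)&=\textstyle\sum_{j=0}^{\ord t}q^{-js},& h_\sph(1)&=(1-q^{-1-s})^{-1}.
\end{aligned}
\end{equation}
The first is a smooth section with the stated value at $1$, because $\int_\cO\chi(t)|t|^s\ee(ty)\,dt=\gamma(1+s,\chi)^{-1}\chi(y)^{-1}|y|^{-1-s}$ for large $|y|$. The second is the spherical section of $I_1(s,1)$. We denote the resulting sections $f_h$ by $f_\chi$ and $f_\sph$.

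\begin{lem}\label{lem:irr}
At $s=0$, the section $f_\sph$ generates an irreducible summand which occurs only once in $I_{2n+1}(0,1)$.
\end{lem}

\begin{proof}
By \cite{KR92}, $I_{2n+1}(0,1)$ is the sum of two inequivalent irreducible representations. They are attached to the split and the non-split quadratic space of dimension $2n+2$ and trivial discriminant. A non-singular $T$ is represented by exactly one of these spaces, and the $T$-th Whittaker functional vanishes on the other summand. The non-singular $T$ in the support of $W$ are represented by the split space. Hence the other component of $f_\sph$ is a square-integrable function on the big cell with vanishing Fourier transform, so it is zero.
\end{proof}

\subsection{The equivariance}
By Lemma~\ref{lem:section}(2), our sections are fixed by $B^u_{n+1}(\cO)\times B_n(\cO)$. The first identity below is the counterpart for Siegel sections of the equivariance of Schwartz functions in \cite[Theorem~2.5.1]{Liu25}, and is likewise proved by comparing supports. The second exhibits a Jordan block.

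\begin{thm}\label{thm:equiv}
Let $s=0$. For $a=\diag(a',a_{n+1})\in D_{n+1}^+$ and $b\in D_n^+$ with $b_n\in\fp$,
\[
 U_aU'_bf_\chi=\chi(a_{n+1})\,U'_{a'b}f_\chi,\qquad
 U_aU_b'f_\sph=U'_{a'b}\big(f_\sph+2\ord(a_{n+1})f_1\big).
\]
\end{thm}

\begin{proof}
A section is determined by its function $W$. Translation by $\nn(Y)$ multiplies $W(T)$ by $\ee(\tr TY)$. Translation by $\mm(A)$ replaces it by $\chi(\det A)^{-1}|\det A|^{n+1}W(T[A])$. Summing first over the Siegel unipotent radicals, we find that $U_aU'_bW$ vanishes unless $\beta$ and $\beta'$ are integral, and that it then equals
\begin{equation}\label{eq:UW}
 \delta_n^{1/2}(a'b)\,\chi(\det a\det b)^{-1}\sum_{u,u'}W\big(T[\diag(ua,u'b)]\big).
\end{equation}
Here $u\in N_{n+1}(\cO)/aN_{n+1}(\cO)a^{-1}$ and $u'\in N_n(\cO)/bN_n(\cO)b^{-1}$. The conditions imposed by $W$ on the diagonal blocks hold automatically, so only the block $x$ matters.

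The sum vanishes unless the leading principal minors of $x_0$ are non-zero. In that case there is a unique factorization $x=\tp u_1\left[\begin{smallmatrix}d\\0\end{smallmatrix}\right]u_2$ with $u_1\in N_{n+1}$, $d\in D_n$, $u_2\in N_n$. The matrix $x$ is integral with $x_0\in\Omega$ if and only if $u_1,u_2$ are integral and $d\in D_n(\cO)$. Passing to $\tp(ua)xu'b$ replaces $(u_1,d,u_2)$ by
\[
 (a^{-1}u_1ua,\ a'db,\ b^{-1}u_2u'b).
\]
For $c\in D_n^+$, let $Z(c)$ be the set of $T$ for which $\beta,\beta',u_1,u_2$ are integral and $cd\in D_n(\cO)$. Then exactly one pair $(u,u')$ contributes if $T\in Z(a'b)$, and none otherwise. Since $t(T[\diag(ua,u'b)])=a_{n+1}^2t(T)$, formula \eqref{eq:UW} becomes
\[
 U_aU'_bW(T)=\delta_n^{1/2}(a'b)\,\mathbf 1_{Z(a'b)}(T)\,\chi(\det2x_0)\,\chi(a_{n+1})^{-1}\omega\big(a_{n+1}^2t(T)\big).
\]
Applying this to the pair $(1,a'b)$ computes $U'_{a'b}W$, and shows that $t(T)\in\cO$ on $Z(a'b)$. Both identities follow, as $\omega(t)=\chi(t)$ for $f_\chi$ and $\omega(t)=1+\ord t$ for $f_\sph$.
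\end{proof}

\subsection{The doubling integral}\label{sec:zeta}
The following definition is used at every place. Let $\pi$ be an irreducible tempered representation of $G_n$. Conjugation by $\diag(1_n,-1_n)$ carries $\pi$ to $\pi^\vee$, and we fix a corresponding isomorphism $\pi^\vee\to\pi$, $\lambda\mapsto\lambda^\natural$. Choose $\vartheta\in G_{2n}(\bZ)$ with lower half $\left[\begin{smallmatrix}1&1&0&0\\0&0&1&-1\end{smallmatrix}\right]$. For $\xi$ unitary and $f\in I_{2n}(\frac12,\xi)$, define $Z(f)\in\pi\otimes\pi$ by
\[
 (\lambda\otimes1)Z(f)=\Big(\int_{G_n}f(\vartheta(g,1))\,\pi^\vee(g)\lambda\,dg\Big)^\natural,\qquad\lambda\in\pi^\vee .
\]
This is the integral of \cite{PSR}. It converges absolutely, and at a finite place it is a rational function of unramified twists of $\xi$ \cite{Yam}.

At $\fp$, let $\pi$ be an irreducible representation induced from a unitary unramified character $\alpha=(\alpha_1,\dots,\alpha_n)$ with all $\alpha_j\ne1$. Let $\ell_\fp$ be evaluation at the identity. It transforms under $B_n$ by $\delta_n^{1/2}\alpha$, so $\ell_\fp\circ U_a=\alpha(a)\ell_\fp$. As in \cite{Liu20}, we reduce the integral to one of Godement--Jacquet type.

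\begin{prop}\label{prop:zeta}
There is a non-zero $v_\fp\in\pi$, independent of $\chi$, such that
\[
 (1\otimes\ell_\fp)Z(f_\chi^\flat)=\prod_{j=1}^n\gamma(1,\alpha_j\chi)^{-1}\cdot v_\fp .
\]
\end{prop}

\begin{proof}
Put $\ell^\natural(\lambda)=\ell_\fp(\lambda^\natural)$. This functional on $\pi^\vee$ also transforms under $B_n$ by $\delta_n^{1/2}\alpha$. We ignore non-zero constants independent of $\chi$ and $\lambda$. For $g=\nn(y_2)\mm(z)w_n\nn(y_1)$ we have $dg=|\det z|^{-n-1}dy_1\,d^\times z\,dy_2$, and
\[
 f^\flat_\chi(\vartheta(g,1))=\chi(\det z)|\det z|^{n+1}\,\mathbf 1_{\Sym_n(\cO)}(y_1)\,\mathbf 1_{\fp^{-1}\Sym_n(\cO)}(y_2)\,\Psi(z),
\]
where $\Psi(z)=\int_\Omega\chi(\det x)\ee(\tr xz)\,dx$. If $\lambda_1$ is the average of $\lambda$ over $\nn(\Sym_n(\cO))$, then
\[
 (\lambda\otimes\ell_\fp)Z(f^\flat_\chi)=\int_{\GL_n}\Psi(z)\chi(\det z)\,\ell^\natural(\mm(z)w_n\lambda_1)\,d^\times z .
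\]
The function $|\det z|^{-(n+1)/2}\ell^\natural(\mm(z)w_n\lambda_1)$ belongs to the principal series of $\GL_n$ induced from $\alpha$. Averaging on the left over a small open subgroup turns it into a matrix coefficient and does not change the integral. The functional equation of \cite{GJ} at $s=1$ therefore gives
\[
 \prod_j\gamma(1,\alpha_j\chi)^{-1}\int_\Omega\ell^\natural(\mm(x^{-1})w_n\lambda_1)\,dx .
\]
Write $x=\tp b_1b_2$ with $b_1,b_2\in\GL_n(\cO)$ upper triangular. The last integral becomes $\ell^\natural(w_n\lambda_2)$, where $\lambda_2$ is the average of $\lambda$ over $B_n(\cO)$. It is independent of $\chi$. Finally, $\ell^\natural\circ w_n$ is a non-zero functional on the Jacquet module for the opposite Borel subgroup, so it is non-zero on some Iwahori-fixed $\lambda$.
\end{proof}

\section{Families of Klingen Eisenstein series}

\subsection{Global setting}
Put $\cO_p=\cO_F\otimes\bZ_p$, and let $\ee$ be the standard additive character of $\bA=\bA_F$. The representation $\Pi$ is tempered everywhere \cite{Car}. By \cite[Theorem~1.5.2]{Art}, it is the transfer of a tempered cuspidal representation $\pi$ of $G_n(\bA)$, occurring with multiplicity one. We may take $\pi$ unramified outside $S$ and above $p$, with $\pi_\sigma$ the holomorphic discrete series of weight $k_{\sigma,j}=m_{\sigma,j}+j$. No $\alpha_{\fp,j}(p)$ is a $p$-adic unit, so $\pi_\fp$ is the full principal series induced from $\alpha_\fp$ \cite{Tad}.

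Fix a non-zero functional $\ell=\bigotimes_v\ell_v$ on $\pi$. Above $p$ it is the one in \S\ref{sec:zeta}. At $\sigma$ it is the pairing with the highest weight vector $v_\sigma$ of the lowest $K$-type. At the other places it is smooth, and outside $S$ it is spherical. By orthogonal projection to $\pi$, we extend $\ell$ to all automorphic forms on $G_n$.

\subsection{$p$-adic forms}
A holomorphic form of weight $k$ on $G_m$ will mean the highest weight component of a vector-valued holomorphic form. For an automorphic form $\varphi$ and $g\in G_m(\bA_f)$, put
\[
 a_\beta(g,\varphi)=e^{2\pi\mathrm{Tr}_{F/\bQ}\tr\beta}\int_{\Sym_m(F)\backslash\Sym_m(\bA)}\varphi(\nn(y)g)\ee(-\tr\beta y)\,dy .
\]
For a holomorphic form, $a_{\beta[b]}(g,\varphi)=b^k a_\beta(\mm(b)_fg,\varphi)$ whenever $b\in\GL_m(F)$ is upper triangular with totally positive diagonal. Here $b^k=\prod_{\sigma,j}\sigma(b_{jj})^{k_{\sigma,j}}$. The coefficients $a_\beta(1,\varphi)$ determine $\varphi$, because congruence subgroups of $\mathrm{SL}_m(F)$ are Zariski dense.

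For $a\in\prod_\fp D^+_m(F_\fp)$, define $\bU_a=a^{k-(1,2,\dots,m)}U_a$ on forms of weight $k$ fixed by $B_m^u(\cO_p)$. Take $a^\star=\diag(p^{mM},\dots,p^{2M},p^M)$, where $p^M\equiv1$ modulo the tame level. For $p$-integral $\beta$ the transformation law gives
\begin{equation}\label{eq:Uq}
 a_\beta(1,\bU_{a^\star}\varphi)=\sum_ua_{\beta[ua^\star]}(1,\varphi),
\end{equation}
where $u$ runs over a finite subset of $N_m(\cO_F)$.

\begin{lem}\label{lem:bound}
Fix a tame level for $G_n$. There is a constant $C$ such that every holomorphic form $\varphi$ of weight $k$ and of this tame level, fixed by $B_n(\cO_p)$, satisfies $|\ell(\varphi)|_p\leq C\sup_\beta|a_\beta(1,\varphi)|_p$.
\end{lem}

\begin{proof}
On the finite-dimensional space of forms of Iwahori level at $p$, the functional $\ell$ is a finite linear combination of Fourier coefficients. This gives $C$. In general $\bU_{a^\star}^N\varphi$ has Iwahori level for large $N$. By \eqref{eq:Uq}, the operator $\bU_{a^\star}$ does not increase the supremum. By ordinarity it multiplies $\ell$ by a unit.
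\end{proof}

Now take $m=n+1$ and fix a neat principal tame level supported in $S$. Consider the $q$-expansions $(g,\beta)\mapsto a_\beta(g,\varphi)$, $g\in G_{n+1}(\bA_f^p)$, of holomorphic forms of all weights which have this tame level and are fixed by $B^u_{n+1}(\cO_p)$. Let $\cV$ be the completion of their $\bC_p$-span for the supremum norm. By the $q$-expansion principle \cite[\S8.4]{Hid04}, $\cV$ is a space of $p$-adic modular forms on the Igusa tower. (Forms are extended by zero to the similitude group.) An element of $\cV$ is a $p$-adic cusp form if its coefficients vanish for all singular $\beta$.

Let $\bH$ be the $\cO_E[[D_{n+1}(\cO_p)]]$-algebra generated by the $\bU_a$ and the spherical Hecke operators outside $S$. It acts continuously on $\cV$. Let $\Lambda$ be the Iwasawa algebra of the pro-$p$ part of $D_{n+1}(\cO_p)$, and let $\bT^0$ be the quotient of $\bH$ acting faithfully on ordinary $p$-adic cusp forms. We need only the following form of cuspidal Hida theory.

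\begin{thm}[{\cite[Theorem~1.1]{Hid02}, \cite[\S8.3]{Hid04}}]\label{thm:hida}
The algebra $\bT^0$ is finite and torsion-free over $\Lambda$, and reduced. For any $c$, there is a Zariski dense set of points of $\mathrm{Spec}\,\bT^0$ coming from cusp forms of Iwahori level at $p$ whose weights satisfy $k_{\sigma,j}-k_{\sigma,j+1}\geq c$ and $k_{\sigma,n+1}\geq c$.
\end{thm}

Reducedness follows from the control theorem in the usual way. The module of ordinary cuspidal families is free over $\Lambda$, and $\bH$ acts semisimply on its specializations at a dense set of such weights.

\subsection{Interpolating Fourier coefficients of Siegel Eisenstein series}\label{sec:siegel}

\subsubsection{The sections away from $p$}
At $\sigma$ we use the differential operators of \cite{Ibu}. Consider the pluriharmonic polynomials on $(\bR^{2n+2})^n$ which are highest weight vectors of weight $(k_{\sigma,j}-n-1)_j$ for $\GL_n$, and let $\{Q_l\}$ be a real orthonormal basis of this space. The sum $\sum_lQ_l(X')Q_l(X'')$ is invariant under $\mathrm O(2n+2)$, so it is a polynomial $Q_\sigma(T_0)$ in the Gram matrix of $(X',X'')$. Let $f_\sigma\in I_{2n+1}(0,\psi_\sigma)$ be the Siegel--Weil section attached to $Q_\sigma(T_0)$ times the Gaussian on $(\bR^{2n+2})^{2n+1}$. It has three properties.
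\begin{enumerate}
\item[(a)] It is obtained from the section of scalar weight $n+1$ by a differential operator which multiplies the $T$-th Fourier coefficient by $Q_\sigma(T_0)$. It generates an irreducible summand occurring only once in $I_{2n+1}(0,\psi_\sigma)$, since this representation is unitary and its $K$-types have multiplicity one.
\item[(b)] For $G_{n+1}\times G_n$ it is holomorphic of weights $(k_\sigma,n+1)$ and $k_\sigma$, by \cite{KV}.
\item[(c)] $Z(f_\sigma|_{G_{2n}})$ is a non-zero multiple of $v_\sigma\otimes v_\sigma$. Indeed, by \cite{KV} each $Q_l$ times the Gaussian is the vector $v_\sigma$ in a copy of $\pi_\sigma$. So $f_\sigma(\vartheta(g,1))$ is a non-zero multiple of $\langle\pi_\sigma(g)v_\sigma,v_\sigma\rangle$, and Schur orthogonality applies.
\end{enumerate}

Let $f^p$ be any element of $\bigotimes_{v\nmid p\infty}I_{2n+1}(0,\psi_v)$ which is spherical outside $S$. Let $\chi$ be a finite order character of $\Gamma$ and put $\xi=\psi\chi$. We regard $f_\sigma$ and $f^p$ as sections for $(s,\xi)$ by keeping their restrictions to the maximal compact subgroups. We normalize all Eisenstein series by the factor
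\[
 L^S(s+n+1,\xi)\prod_{j=1}^nL^S(2s+2j,\xi^2),
\]
which is the usual one both for $I_{2n+1}(s,\xi)$ and for $I_{2n}(s+\frac12,\xi)$.

Let $\Eis_\chi$ be the value at $s=0$ of the Siegel Eisenstein series on $G_{2n+1}$ with the sections $f_{\chi_\fp}$ above $p$. For $J\subset\{1,\dots,r\}$, define $\Eis^J$ in the same way with $\chi=1$, using $f_1$ at $\fp_i$ for $i\in J$ and $f_\sph$ for $i\notin J$. The point $s=0$ is on the unitary axis, so there is no pole and the Eisenstein map is equivariant. Hence these series restrict to holomorphic forms on $G_{n+1}\times G_n$.

\subsubsection{The constant term}
Consider the parabolic subgroup of $G_{2n+1}$ with Levi factor $\GL_1\times G_{2n}$, where $\GL_1\subset G_1$. By \cite[\S2]{KR88}, the constant term along it of the Eisenstein series of a section $f$, restricted to $G_{2n}$, is
\begin{equation}\label{eq:ct}
 \Eis_{2n}\big(s+\tfrac12,f|_{G_{2n}}\big)+\Eis_{2n}\big(s-\tfrac12,\tilde f\big).
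\end{equation}
Here $\tilde f(w_{2n}\nn(Y_0))$ is the integral of $f(w_{2n+1}\nn(Y))$ over the middle column of $Y$. The group $\GL_1$ acts on the two terms by $\xi|\cdot|^{n+1+s}$ and $\xi^{-1}|\cdot|^{n+1-s}$. These differ at $s=0$, so each term is regular there.

For $\Eis_\chi$ the second term is zero. Indeed, for $\mathrm{Re}(s)\gg0$, Fourier inversion expresses $\tilde f_{\chi_\fp}$ through the values of $W$ at matrices with zero middle column, and $\omega(0)=0$ in the first line of \eqref{eq:h}.

\begin{prop}\label{prop:measure}
For $g\in G_{2n+1}(\bA_f^p)$ and $T\in\Sym_{2n+1}(F)$, the function $\chi\mapsto a_T(g,\Eis_\chi)$ is a bounded measure on $\Gamma$. Its norm is bounded independently of $g$ and $T$.
\end{prop}

\begin{proof}
By (a) and \eqref{eq:twist}, the coefficient vanishes unless $T$ is totally positive semi-definite and $p$-integral, and $T_0$ lies in the support of $\phi_{\chi_\fp}$ for all $\fp$. So $T$ has rank $2n+1$ or $2n$.

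If $T$ is non-singular, the coefficient is a product of local Whittaker integrals.
\begin{itemize}
\item At $\sigma$ we get a constant times $Q_\sigma(T_0)$ \cite{Shi82}. This is $p$-adically bounded.
\item At $\fp$ we get $\chi_\fp(t(T)\det2x_0)$, the value of $\chi$ at an element of $\Gamma$.
\item At $v\nmid p\infty$, the Iwasawa decomposition reduces us to $g_v\in G_{2n+1}(\cO_v)$, up to a $p$-adic unit and a power of $\chi_v(\varpi_v)$. For $v\notin S$, the normalized integral is a polynomial in $\xi_v(\varpi_v)q_v^{-n-1}$ with integer coefficients, equal to $1$ for almost all $v$ \cite[Theorem~13.6]{Shi97}. For $v\in S$, it is an integral over a large compact open subgroup \cite{Kar}. Hence it is a Laurent polynomial in $\chi_v(\varpi_v)$, with coefficients in the $\overline\bZ_p$-span of the finitely many values of the section on $G_{2n+1}(\cO_v)$.
\end{itemize}
This proves the claim for non-singular $T$.

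If $T$ has rank $2n$, a $p$-integral unipotent matrix clears its middle row and column. This matrix fixes the sections above $p$, so after changing $g$ we may assume that the middle row is zero. The coefficient is then the $T_0$-th coefficient of the first term of \eqref{eq:ct}. The computation above, now on $G_{2n}$ and using Lemma~\ref{lem:section}(1), expresses it as a uniformly bounded measure times
\[
 N_{F/\bQ}(\det T_0)^{1/2}\prod_{\fp\mid p}\gamma(1,\chi_\fp)^{-1}\cdot L^S(1,\psi\varepsilon\chi).
\]
Here $\varepsilon$ is the quadratic character attached to $(-1)^n\det T_0$. The norm is a $p$-adic unit, and $\psi\varepsilon$ is totally odd and trivial at all $\fp\mid p$. By the functional equation, the remaining expression is $L^{p\infty}(0,\psi^{-1}\varepsilon\chi^{-1})$, multiplied by a fixed constant, by the inverse Euler factors at the finite places of $S$ prime to $p$, and by epsilon factors at finite places prime to $p$. Each such epsilon factor is a $p$-adic unit times a power of $\chi_v(\varpi_v)$. The values $L^{p\infty}(0,\psi^{-1}\varepsilon\chi^{-1})$ form an integral measure by \cite{DR}.
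\end{proof}

\subsection{A combination of Eisenstein series which is cuspidal}

\subsubsection{The families}
Define holomorphic forms on $G_{n+1}$ by
\[
 \cE_\chi=(1\otimes\ell)\Eis_\chi,\qquad\cG_J=(1\otimes\ell)\Eis^J,\qquad\cG=\cG_\emptyset .
\]
Apply Proposition~\ref{prop:measure} and Lemma~\ref{lem:bound} to finite linear combinations of characters. They show that $\chi\mapsto\cE_\chi$ is a bounded measure with values in $\cV$. Integrating $\kappa^X=\exp(X\log_p\kappa)$ against it gives
\[
 \cE(X)\in\cV[[X]],\qquad\cE(0)=\cE_1=\cG_{\{1,\dots,r\}}.
\]

By the pullback formula \cite{Gar}, $\cE_\chi$ is a Klingen Eisenstein series induced from $\pi$ and $\psi\chi$. Its Satake parameters outside $S$ are those of $\Pi\boxplus\psi\chi\boxplus(\psi\chi)^{-1}$. The same holds for $\cG_J$ with $\chi=1$. Applying $\ell$ to Theorem~\ref{thm:equiv} gives, for $a\in D_{n+1}^+(F_\fp)$ and $\fp=\fp_i$,
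\begin{equation}\label{eq:eigen}
\begin{aligned}
 \bU_a\cE_\chi&=\prod_{j\leq n}\eta_{\fp,j}(a_j)\cdot\chi_\fp(a_{n+1})\,\cE_\chi,\\
 \bU_a\cG_J&=\prod_{j\leq n}\eta_{\fp,j}(a_j)\cdot\big(\cG_J+2\ord_i(a_{n+1})\,\cG_{J\cup\{i\}}\big),
\end{aligned}
\end{equation}
where the last term is omitted if $i\in J$.

\subsubsection{Their constant terms}
For a holomorphic form $\varphi$ on $G_{n+1}$, let $\Phi\varphi$ be the function
\[
 (g,\beta_0)\longmapsto a_{\diag(\beta_0,0)}(g,\varphi),\qquad g\in G_{n+1}(\bA^p_f),\quad\beta_0\in\Sym_n(F).
\]
The operator $\Phi$ extends to $\cV$. We say that such a function has type $\xi$ if it transforms under left translation by $\GL_1(\bA_f^p)\subset G_1(\bA_f^p)$ via $\xi|\cdot|^{n+1}$.

\begin{prop}\label{prop:const}
\textup{(1)} The measure $\mu$ of \eqref{eq:interp} exists.

\textup{(2)} For every $f^p$ there is a function $b(X)$ of $(g,\beta_0)$, with values in $\bC_p[[X]]$, such that $\Phi\cE(X)=L_p(1+X)\,b(X)$. The function $b(0)$ has type $\psi$, and $\Phi\cG-L^*b(0)$ has type $\psi^{-1}$.

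\textup{(3)} One can choose $f^p$ so that $\cE(0)\neq0$.
\end{prop}

\begin{proof}
Apply $1\otimes\ell$ to the first term of \eqref{eq:ct}, for the section translated by $g\in G_{n+1}(\bA_f^p)$. The basic identity of the doubling method \cite{PSR} expresses the result as an element of $\pi$. By Lemma~\ref{lem:section}(1), Proposition~\ref{prop:zeta} and (c), it is a fixed non-zero constant times
\begin{equation}\label{eq:first}
 \prod_{\fp\mid p}\Big(h_\fp(1)\prod_j\gamma(1,\alpha_{\fp,j}\chi_\fp)^{-1}\Big)L^S(1,\Pi\otimes\psi\chi)\cdot\bigotimes_{v\mid p\infty}v_v\otimes z_\chi(g).
\end{equation}
Here $h_\fp$ is the section chosen in \eqref{eq:h}. The vector $z_\chi(g)$ is given by the local integrals $(1\otimes\ell_v)Z$ at the places $v\nmid p\infty$, divided by their unramified values outside $S$. For fixed $g$ it lies in a finite-dimensional space. It is a rational function of finitely many $\chi_v(\varpi_v)$, regular at every finite order $\chi$.

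Let $b_\chi(g,\beta_0)$ be the $\beta_0$-th Fourier coefficient of $\bigotimes v_v\otimes z_\chi(g)$, multiplied by the fixed constant. Then $\Phi\cE_\chi$ is $b_\chi$ times the right side of \eqref{eq:interp}.

Restriction from $I_{2n+1}(0,\psi_v)$ to $I_{2n}(\frac12,\psi_v)$ is surjective. For $v\in S$, $v\nmid p\infty$, we can therefore choose a section whose restriction is supported on $P_{2n}\vartheta(K_v\times1)$ and equals $1$ on $\vartheta(K_v\times1)$, where $K_v\subset G_n(\cO_v)$ is a small open subgroup. Then $z_\chi(1)$ is non-zero and independent of $\chi$. Since $\chi\mapsto\cE_\chi$ is a measure, (1) follows.

For arbitrary $f^p$, clearing the denominator of $b_\chi(g,\beta_0)$ gives an identity of bounded measures. We integrate $\kappa^X$ against it and let $b(X)$ be the Taylor expansion of $b_\chi$ at $\chi=1$. For $\cG$ we have $h_\fp(1)=(1-q_\fp^{-1})^{-1}$, so the first term of \eqref{eq:ct} contributes $L^*b(0)$. The two terms have types $\psi$ and $\psi^{-1}$. This proves (2).

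For (3), take $f^p$ as in the proof of (1), and translate $\cE_1$ by $w_1\in G_1(\cO_p)$. By Lemma~\ref{lem:section}(1), the part of type $\psi$ of its constant term is \eqref{eq:first} with $h_\fp(1)$ replaced by $h_1(w_1)=1$. This is non-zero at $g=1$.
\end{proof}

\subsubsection{The cuspidal combination}
Fix $f^p$ as in Proposition~\ref{prop:const}(3). By the functional equation, $\Eis^\emptyset$ is also the Eisenstein series of a section of $I_{2n+1}(0,\psi^{-1})$, namely the image of its section under the global intertwining operator. At $v\mid p\infty$ we have $\psi_v=\psi_v^{-1}$. By Lemma~\ref{lem:irr}, property (a) and Schur's lemma, the image has the same components at these places. So $\Eis^\emptyset$ also arises from the construction of \S\ref{sec:siegel} for $\psi^{-1}$ and some tame section $f'^{\,p}$.

We mark the objects attached to $(\psi^{-1},f'^{\,p})$ with a prime. Thus $\cG'=\cG$. We take the tame level small enough for both families. Comparing types in Proposition~\ref{prop:const}(2), and using $\psi\neq\psi^{-1}$, gives
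\begin{equation}\label{eq:PhiG}
 \Phi\cG=L^*b(0)+L'^*b'(0).
\end{equation}
Put $l(X)=L_p(1+X)/L^*$ and $l'(X)=L'_p(1+X)/L'^*$, where the prime does not denote a derivative. These power series are non-zero.

\begin{prop}\label{prop:cusp}
Let $M=\ord_X(ll')$. The coefficients of $1,X,\dots,X^M$ in
\[
 \cF=l'\,\cE(X)+l\,\cE'(X)-ll'\,\cG
\]
are ordinary $p$-adic cusp forms.
\end{prop}

\begin{proof}
By \eqref{eq:eigen}, these coefficients lie in a finite-dimensional space on which the $\bU_a$ have unit eigenvalues. So they are ordinary. By Proposition~\ref{prop:const}(2) and \eqref{eq:PhiG},
\[
 \Phi\cF=ll'\big(L^*(b(X)-b(0))+L'^*(b'(X)-b'(0))\big)\equiv0\pmod{X^{M+1}}.
\]

It remains to see that $\Phi$ accounts for all singular coefficients. Suppose that $\beta v=0$ with $v\neq0$, and that some $T$ with upper left block $\beta$ contributes to one of our Siegel Eisenstein series. Since $T$ is semi-definite, $\tp vx=0$. Since $x$ is integral and $x_0$ is invertible at $p$, the vector $v$ can be scaled to be $p$-integral with last entry $1$. Thus $\beta=\diag(\beta_0,0)[u]$ for a $p$-integral $u\in N_{n+1}(F)$. For each of the forms $\varphi=\cE_\chi,\cE'_\chi,\cG$ we then have $a_\beta(g,\varphi)=\Phi\varphi(\mm(u)^p_fg,\beta_0)$.
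\end{proof}

\section{The leading term formula}

\subsection{Galois representations}
Put $\cN=\cO_E[\epsilon_1,\dots,\epsilon_r]/(\epsilon_1^2,\dots,\epsilon_r^2)$. By \eqref{eq:eigen}, there is a homomorphism $\bH\to\cN$ for which the linear map $\cN\to\cV$, $\prod_{i\in J}\epsilon_i\mapsto\cG_J$, is $\bH$-linear. The families $\cE$ and $\cE'$ give two surjections $\bH\to\cO_E[[\Gamma]]$. Let $\bT$ be the image of $\bH$ in
\[
 \bT^0\times\cO_E[[\Gamma]]\times\cO_E[[\Gamma]]\times\cN .
\]
It is finite over $\Lambda$. The forms $\cE(0)$ and $\cE'(0)$ have the same eigensystem $\bT\to E$. Let $(A,\fm)$ be the completed local ring of $\bT$ at its kernel. By flatness,
\begin{equation}\label{eq:A}
 A\subset A^0\times E[[X]]\times E[[X]]\times\cN[1/p],\qquad A^0=\bT^0\otimes_\bT A .
\end{equation}
The ring $A^0$ is reduced, because $\bT^0$ is reduced and excellent.

Define characters $\boldsymbol\eta_{\fp,j}:F_\fp^\times\to\bT^\times$ by $\bU_a=\prod_{j=1}^{n+1}\boldsymbol\eta_{\fp,j}(a_j)$, and view them as characters of $\Gal_{F_\fp}$. On the last three factors of \eqref{eq:A} we have $\boldsymbol\eta_{\fp,j}=\eta_{\fp,j}$ for $j\leq n$. These factors carry the Galois representations $\rho\oplus\xi\oplus\xi^{-1}$, where
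\begin{equation}\label{eq:table}
\begin{array}{c|ccc}
 &\cE&\cE'&\cG\\\hline
 \xi&\psi\kappa^X&\psi\kappa^{-X}&\psi\\
 \boldsymbol\eta_{\fp_i,n+1}&\kappa^X&\kappa^X&1+2\epsilon_i\ord_i
\end{array}
\end{equation}
They are orthogonal, since $\rho$ is irreducible, self-dual and of odd dimension.

\begin{prop}\label{prop:galois}
There is a continuous pseudo-character $\tau:\Gal_{F,S}\to\bT$ of dimension $2n+3$ which sends Frobenius elements to the traces of the Satake parameters. Let $K$ be an algebraic closure of the residue field of $A^0$ at a minimal prime, and let $W$ be the semisimple representation over $K$ with trace $\tau$. Then $W$ is irreducible and orthogonal. For each $\fp\mid p$, it has a $\Gal_{F_\fp}$-stable flag $(W_j)$ with successive characters
\[
 \boldsymbol\eta_{\fp,1},\dots,\boldsymbol\eta_{\fp,n+1},\ 1,\ \boldsymbol\eta_{\fp,n+1}^{-1},\dots,\boldsymbol\eta_{\fp,1}^{-1}.
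\]
\end{prop}

\begin{proof}
Let $y$ be a point as in Theorem~\ref{thm:hida}, with $c$ large. The valuations of its exponents at $\fp$ are far from each other and from zero. So the corresponding principal series is irreducible \cite{Tad}, and the automorphic representation is unramified above $p$. No two entries of its infinitesimal character differ by $1$, so its Arthur parameter is a sum of self-dual cuspidal representations.

By \cite[Theorem~2.1.1]{BGGT} and the sign theorem of \cite{BC11}, there is a semisimple orthogonal Galois representation $\rho_y$ attached to $y$. It is pure of weight zero, and crystalline with distinct Hodge--Tate weights at each embedding. Ordinarity and weak admissibility give it a flag with the stated characters \cite[\S2.7]{Ger}. Density, reducedness and Chebotarev's theorem now give $\tau$ on $\bT^0$, and then on $\bT$.

\smallskip\noindent\underline{The flags.}
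Call the listed characters $\zeta_1,\dots,\zeta_{2n+3}$. For $g_j\in\Gal_{F_\fp}$, the product
\[
 (g_1-\zeta_1(g_1))\cdots(g_{2n+3}-\zeta_{2n+3}(g_{2n+3}))
\]
kills every $\rho_y$. By density it lies in the kernel of the trace form over $\bT^0$, so it kills $W$. Hence $W$ has a stable filtration whose $j$-th graded piece is $\zeta_j$-isotypic. The $\zeta_j$ are distinct over $K$, since $\Lambda$ injects into $K$. Their sum is $\tau|_{\Gal_{F_\fp}}$, so each graded piece is a line.

\smallskip\noindent\underline{Irreducibility.}
We first note that $\rho_y$ has no two-dimensional summand with trivial determinant. If such a summand were irreducible, it would be self-dual and occur once, so it would be orthogonal. Its image would lie in the abelian group $\mathrm{SO}_2$, a contradiction. If it were $\delta\oplus\delta^{-1}$, then $\delta$ would be a de Rham character of weight zero of a totally real field, hence of finite order. The Hodge--Tate weight $0$ would then occur twice.

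It follows that $W$ has no such summand either. Otherwise its trace would be integral over an irreducible component of $\bT^0[1/p]$, and we could specialize it at a point $y$ of that component.

The integral closure in $K$ of the image of $A$ is a local ring. The traces of the constituents of $W$ lie in it, and they reduce to partial sums of $\tr\rho+\psi+\psi^{-1}$. The constituent whose reduction contains $\rho$ is the only one of dimension at least $3$. So it is self-dual, and so is its complement $W'$. If $\dim W'=1$, then $\psi^2=1$. If $\dim W'=2$, then $\det W'$ is a quadratic character which reduces to $1$, hence is trivial. Both cases are excluded. Thus $W$ is irreducible. Being self-dual of odd dimension, it is orthogonal.
\end{proof}

\subsection{A Hecke operator which kills cusp forms}

\begin{thm}\label{thm:z}
Under the hypotheses of Theorem~\ref{thm:A}, there exists $z\in A$ whose image in \eqref{eq:A} is
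\[
 \big(0,\ \ (4X)^r(\sL+O(X)),\ \ 0,\ \ 4^r\epsilon_1\cdots\epsilon_r\big).
\]
\end{thm}

\begin{proof}
Take the direct sum of the representations $W$, over all minimal primes of $A^0$, and of the three representations in \eqref{eq:table}. Let $R$ be the $A$-algebra of endomorphisms of this sum generated by $\Gal_{F,S}$. It is Cayley--Hamilton for $\tau$. The orthogonal forms give it an anti-involution $*$ with $g^*=g^{-1}$.

Since each $W$ is irreducible, an element of $R$ is determined by finitely many traces $\tau(\,\cdot\,g)$ together with its matrix entries on the other three summands. Hence $R$ is finite over $A$. By the Artin--Rees lemma, $\Gal_{F,S}$ acts continuously on every $R$-module of finite length.

Let $\mathfrak r$ be the radical of $R$. By \cite[Theorem~1.4.4 and \S1.8]{BC09}, we have $R/\mathfrak r=\End(\rho)\times E\times E$. The three central idempotents lift to orthogonal idempotents $e_\rho,e_+,e_-$, belonging to $\rho,\psi,\psi^{-1}$, such that
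\[
 e_+^*=e_-,\qquad e_\rho Re_\rho\cong M_{2n+1}(A),\qquad e_\pm Re_\pm=Ae_\pm .
\]
Fix a rank one idempotent $e\in e_\rho Re_\rho$ and a basis of $e\rho$. Put $\cP=Re_+$ and $C=e\cP$.

\smallskip\noindent\underline{Cohomology classes.}
An element of $e_-Re_+$ is a map from an isotropic line to its dual, so it is self-adjoint. In particular $e_-ge_+=e_-g^{-1}e_+$. Expanding $e_-g^{-1}ge_+=0$ gives
\[
 2\tau(e_+g)\,e_-ge_+=-e_-g^{-1}e_\rho ge_+ .
\]
As $\tau(e_+g)$ is a unit, $e_-Re_+=e_-Re_\rho Re_+$. We also have $e_\rho Re_-Re_\rho\subset\fm e_\rho Re_\rho$. Inserting $1=e_\rho+e_++e_-$ between the two factors of $\mathfrak r^2$, we obtain $e\,\mathfrak r^2\cP=\fm C$. So the $\rho$-isotypic part of $\mathfrak r\cP/\mathfrak r^2\cP$ is $\rho\otimes C/\fm C$.

A non-zero linear form $\lambda$ on $C/\fm C$ therefore defines a quotient of $\cP$ which is an extension of $\psi$ by $\rho$. It does not split, because $\cP/\mathfrak r\cP=\psi$. This gives an injective linear map $\lambda\mapsto c^\lambda\in H^1(\Gal_{F,S},V)$.

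\smallskip\noindent\underline{Their restrictions above $p$.}
Fix $\fp=\fp_j$, and let $R_j\subset R$ be the $A$-algebra generated by $\Gal_{F_\fp}$. Its simple modules are the characters occurring in $\rho|_{\Gal_{F_\fp}}$. Choose orthogonal idempotents $e^>,e^=,e^<$ in $R_j$ with sum $1$ and with $e^=$ self-adjoint. We take them to belong to the characters of $\Fil_\fp^+$, to the trivial character, and to the characters of $\rho/\Fil_\fp^0$, respectively. The flags show that $e^<R_je^==0$.

In $R$, write $e^==e_{j,+}+e_{j,0}+e_{j,-}$ as a sum of orthogonal rank one idempotents belonging to $\psi,\rho,\psi^{-1}$, with $e_{j,+}^*=e_{j,-}$. The element $v_j=e_{j,+}e_+$ is congruent to $e_+$ modulo $\mathfrak r$, so it generates $\cP$. Choose $y_j\in eRe_{j,0}$ outside $\mathfrak r$. For $g\in\Gal_{F_\fp}$, define
\begin{align*}
 \theta_j(g)&=y_j(g-g^{-1})v_j\in C,\\
 \nu_j(g)&=\tau\big(e_{j,+}(g-g^{-1})\big)+\boldsymbol\eta_{\fp,n+1}(g)-\boldsymbol\eta_{\fp,n+1}(g)^{-1}\in A,
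\end{align*}
and extend both functions linearly to $A[\Gal_{F_\fp}]$.

The restriction of $c^\lambda$ at $\fp$ is represented by $g\mapsto(g-1)v_j$. This cocycle is killed by $e^<$, so it takes values in $\Fil^0_\fp$. Hence $c^\lambda\in\cH$. The element $y_j$ induces an isomorphism $\Fil_\fp^0/\Fil_\fp^+\cong e\rho=E$, which we use to define the components of classes in $\cH$. Then
\begin{equation}\label{eq:theta}
 \lambda(\theta_j(g))=2c_j^\lambda(g).
\end{equation}
If $\lambda$ kills all values of all $\theta_j$, then $c^\lambda\in\Sel(V)=0$, so $\lambda=0$. By Nakayama's lemma,
\begin{equation}\label{eq:gen}
 C=\sum_j\theta_j\big(A[\Gal_{F_{\fp_j}}]\big).
\end{equation}

\smallskip\noindent\underline{The definition of $z$.}
Since \eqref{eq:res} is an isomorphism, there are $u_{ij}\in(1+\fp_j\cO_{\fp_j})\otimes_{\bZ_p}E$ such that
\[
 c_i(p)+\sum_jc_j(u_{ij})=0\qquad\text{for all }c\in\cH .
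\]
Taking $c=c^{(j)}$ shows that $\log_j(u_{ij})=\sL_{ij}$. Choose $g^0_{ij}\in E[\Gal_{F_{\fp_j}}]$ which maps to $p^{\delta_{ij}}u_{ij}$ under the $E$-linear extension of the inverse reciprocity map. By \eqref{eq:theta}, the sum $\sum_j\theta_j(g^0_{ij})$ is killed by every $\lambda$, so it lies in $\fm C$. By \eqref{eq:gen}, there are $g_{ij}\in A[\Gal_{F_{\fp_j}}]$, congruent to $g_{ij}^0$ modulo $\fm$, such that
\begin{equation}\label{eq:rel}
 \sum_j\theta_j(g_{ij})=0,\qquad1\leq i\leq r .
\end{equation}
We put $z=\det\big(\nu_j(g_{ij})\big)$.

\smallskip\noindent\underline{The image of $z$ in $A^0$.}
Fix $K$ and $W$ as in Proposition~\ref{prop:galois}, and a basis $w$ of $e_+W$. For a given $j$, the quadratic space $e^=W$ has a basis $w_+=v_jw$, $w_0$, $w_-$ adapted to $e_{j,+},e_{j,0},e_{j,-}$. The vectors $w_\pm$ are isotropic and orthogonal to $w_0$. The operator $Y(g)=e^=(g-g^{-1})e^=$ is skew, so
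\[
 Y(g)w_+=a(g)w_++d(g)w_0,\qquad a(g)=\tau\big(e_{j,+}(g-g^{-1})\big),
\]
for some $d(g)\in K$. Moreover $\theta_j(g)w=d(g)\,y_jw_0$.

The space $e^=W$ maps isomorphically onto $W_{n+3}/W_n$. So it contains a non-zero vector $u$ on which every $Y(g)$ acts by $\boldsymbol\eta_{\fp,n+1}(g)-\boldsymbol\eta_{\fp,n+1}(g)^{-1}$. The identity $(Y(g)w_+,u)=-(w_+,Y(g)u)$ reads
\[
 d(g)\,(w_0,u)=-\nu_j(g)\,(w_+,u).
\]
If both inner products vanish, then $u$ is a multiple of $w_+$ and $d=0$. In all cases, either $\nu_j$ vanishes identically in $K$, or there is a vector $x_j$ in the line $eW$ such that $\theta_j(g)w=\nu_j(g)x_j$ for all $g$.

If the first alternative holds for some $j$, then the matrix $(\nu_j(g_{ij}))$ has a zero column. Otherwise \eqref{eq:rel} gives $\sum_j\nu_j(g_{ij})x_j=0$ for all $i$. As $W$ is irreducible, $Cw\neq0$, so by \eqref{eq:gen} the $x_j$ are not all zero. In both cases $z=0$ in $K$. Since $A^0$ is reduced, $z=0$ in $A^0$.

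\smallskip\noindent\underline{The other three images.}
On $\rho\oplus\xi\oplus\xi^{-1}$, the idempotent $e_{j,+}$ is the projection to $\xi$. So $\nu_j$ can be read off from \eqref{eq:table}.

For $\cE$, we have $\nu_j=2(\kappa^X-\kappa^{-X})=4X\log_j+O(X^2)$. Hence $\nu_j(g_{ij})=4X\sL_{ij}+O(X^2)$.

For $\cE'$, we have $\nu_j=(\kappa^{-X}-\kappa^X)+(\kappa^X-\kappa^{-X})=0$.

For $\cG$, we have $\nu_j=4\epsilon_j\ord_j$. Hence $\nu_j(g_{ij})=4\epsilon_j(\delta_{ij}+n_{ij})$ with $n_{ij}\in(\epsilon_1,\dots,\epsilon_r)$, and the determinant is $4^r\epsilon_1\cdots\epsilon_r$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The ring $A$ acts on $\cE(X)$, $\cE'(X)$ and $\cG$ through the last three factors of \eqref{eq:A}. By Proposition~\ref{prop:cusp}, it acts on $\cF\bmod X^{M+1}$ through $A^0$. So the element $z$ of Theorem~\ref{thm:z} satisfies $z\cF\equiv0$. Since $\epsilon_1\cdots\epsilon_r$ corresponds to $\cG_{\{1,\dots,r\}}=\cE(0)$, this says that
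\[
 l'\,(4X)^r(\sL+O(X))\,\cE(X)\equiv4^r\,ll'\,\cE(0)\pmod{X^{M+1}}.
\]
Divide by $4^rl'$, and take a Fourier coefficient at which $\cE(0)$ is non-zero. We get
\[
 X^r(\sL+O(X))\equiv l(X)\pmod{X^{\ord_X(l)+1}}.
\]
This forces $\ord_X(l)\geq r$, and then $l(X)=\sL X^r+O(X^{r+1})$. As $l(X)=L_p(1+X)/L^*$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
By \cite{NT}, $\Pi$ is cuspidal. It is unramified and ordinary above $p$. Since $\pi_0$ is not CM, the Zariski closure of the image of its Galois representation contains $\mathrm{SL}_2$. So $\rho$ is absolutely irreducible on $\Gal_{K(\mu_{p^\infty})}$ for every finite extension $K$ of $F$.

The representation $V$ is pure of weight zero at all finite places \cite{Car}. Hence $H^1(F_v,V)=H^1_f(F_v,V)$ for $v\nmid p$, and $H^1(F_\fp,\Fil_\fp^+)=H^1_f(F_\fp,\Fil_\fp^+)$. It follows that $\Sel(V)\subset H^1_f(F,V)$.

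Let $F_\psi$ be the cyclic extension cut out by $\psi$. Put $K=F_\psi$ if $n$ is even, and $K=F_\psi(\sqrt{-1})$ if $n$ is odd. Then $K$ is a CM field. Let $K^+$ be its maximal totally real subfield and $\varepsilon$ the quadratic character of $K/K^+$. We have $V|_{\Gal_{K^+}}=\rho\otimes\varepsilon^{n+1}$.

The base change of $\Pi$ to $K$ is cuspidal, regular algebraic and conjugate self-dual, and its Galois representation is irreducible over $K(\mu_{p^\infty})$. Under these conditions, \cite[Theorem~1]{Tho} states that $H^1_f(K^+,\mathrm{ad})=0$, where $\mathrm{ad}$ is the adjoint representation for the unitary group. In our case
\[
 \mathrm{ad}=\wedge^2\rho\oplus(\Sym^2\rho\otimes\varepsilon).
\]
By the Clebsch--Gordan formula, $\rho$ occurs in $\wedge^2\rho$ if $n$ is odd, and in $\Sym^2\rho$ if $n$ is even. Thus $V|_{\Gal_{K^+}}$ is a summand of $\mathrm{ad}$, and $H^1_f(F,V)=0$. Theorem~\ref{thm:A} applies.
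\end{proof}

\begin{rmk}
Greenberg also conjectured that $\sL\neq0$, which we do not prove. By Theorem~\ref{thm:A}, this is equivalent to $\ord_{s=1}L_p(s)=r$. The hypothesis $\psi^2\neq1$ is essential to our method. It separates the two constant terms in \eqref{eq:PhiG}, and it makes $\rho\oplus\psi\oplus\psi^{-1}$ multiplicity free.
\end{rmk}

\end{document}
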